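\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Mon{Mon}
\DeclareMathOperator\Image{Im}
\DeclareMathOperator\soc{soc}
\DeclareMathOperator\Frob{Frob}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\mP}{\mathbb P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Np}{\mathrm N\mathfrak p}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Hilbert irreducibility for all iterates]{Hilbert irreducibility for all iterates and applications to arboreal representations}
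\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a rational function $f$ of degree $d\ge 2$ over a number field and a finite map of curves $h:X\to\mP^1$, we show that for almost all $a$, the fibers of $f^{\circ n}\circ h$ over $a$ are irreducible for all $n$ simultaneously. The same holds in families. This proves the eventual stability conjecture for every rational function at almost all base points. For polynomials without solvable composition factors, postcritically finite or not, we deduce that at almost all base points the arboreal representation is large at every level. We also show that almost all monic integer polynomials of degree $d$ have all iterates irreducible and, for $d\ge 3$, that the prime divisors of each of their orbits have density $0$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Hilbert's irreducibility theorem (HIT) is the basic tool for passing from monodromy groups to Galois groups over a number field $K$. In arithmetic dynamics it is applied to the iterates $f^{\circ n}$ of a rational function $f\in K(x)$ of degree $d\ge 2$. For each $n$, the image
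$$\Image\rho^{(n)}_{f,a}:=\Gal(f^{\circ n}(x)-a,K)$$
of the arboreal representation equals $\Mon(f^{\circ n}):=\Gal(f^{\circ n}(x)-t,K(t))$ for all $a\in K$ outside a thin set. This thin set depends on $n$, and a countable union of thin sets may be all of $K$. Over general hilbertian fields, the infinite Galois group can indeed drop at every specialization \cite{DK,Got}. The central questions of the subject, however, concern one value $a$ and all $n$, cf.\ \cite[\S5]{BIJMST}. We recall three of them.

The first concerns irreducibility. Call $f$ {\it stable} over $a$ if all fibers $(f^{\circ n})^{-1}(a)$ are reduced and irreducible over $K$, and {\it eventually stable} if the number of irreducible factors of $f^{\circ n}(x)-a$ is bounded. Jones and Levy \cite{JL} conjecture that $f$ is eventually stable over every nonperiodic $a$. This is a standing hypothesis in finite index theorems, even in those which assume the conjectures of Vojta, see e.g.\ \cite{BT}.

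The second concerns the size of the image. K\"onig, Neftin and Rosenberg \cite{KNR} proved that if $f\in K[x]$ is indecomposable of degree $d\ge5$ and not linearly related\footnote{Polynomials $f,g$ are linearly related if $f=\lambda\circ g\circ\mu$ for linear $\lambda,\mu\in\overline K[x]$.} to $x^d$ or to the Chebyshev polynomial $T_d$, then the kernel of $\Mon(f^{\circ n})\to\Mon(f^{\circ (n-1)})$ is {\it large}, that is, contains $\soc(\Mon(f))^{d^{n-1}}$. They left open whether there are infinitely many $a$ for which the kernel of $\Image\rho^{(n)}_{f,a}\to\Image\rho^{(n-1)}_{f,a}$ is large, even just for infinitely many $n$.

The third goes back to Odoni \cite{Odoni}. It asks for the density of primes modulo which an orbit of $f$ meets $a$. This density is expected to be $0$ in most cases, whereas HIT only makes it smaller than a prescribed $\varepsilon>0$.

In this paper we show that HIT holds for all iterates at once, and use this to answer these questions for almost all $a$. Here {\it almost all} means outside a sparse set in the sense of \S\ref{sec:sparse}. Such sets have density $0$ both in $K$ and in $O_K$. For $K=\Q$ and every $A>0$, a sparse set contains $O(B/(\log B)^A)$ integers and $O(B^2/(\log B)^A)$ rational numbers of height at most $B$.

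\begin{theorem}\label{thm:hit}
Let $f\in K(x)$ have degree $d\ge2$, and let $h:X\to\mP^1_K$ be a finite map from a smooth irreducible curve over $K$. Then for almost all $a\in K$, the fiber of $f^{\circ n}\circ h$ over $a$ is reduced and irreducible for every $n\ge0$. In particular, $f$ is stable over almost all $a\in K$.
\end{theorem}

There is no condition on the critical orbits of $f$ or on its reductions. Earlier criteria for stability in arbitrary degree rest on total ramification at a prime. They apply when $f$ has purely inseparable reduction, or when $f$ is a polynomial and $a$ is not integral, see \cite{Odoni,JL}. In another direction, for $f\in\Q[x]$ outside an explicit list and for each fixed $n\ge2$, only finitely many integers $a$ have their first reducible fiber at level $n$ \cite{BKN,Koenig}. These results do not bound the union over $n$ of the finite exceptional sets.

The freedom to choose $h$ gives control over Galois groups as well:

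\begin{theorem}\label{thm:large}
Let $f=f_1\circ\cdots\circ f_r$, where the $f_i\in K[x]$ are indecomposable of degree $d_i\ge5$ and not linearly related to $x^{d_i}$ or $T_{d_i}$. Let $d:=\deg f$, and let $\Lambda$ be the last term of the derived series of $\Gamma:=\Mon(f)$. Then for almost all $a\in K$,
$$\ker\big(\Image\rho^{(n)}_{f,a}\to\Image\rho^{(n-1)}_{f,a}\big)\supseteq\Lambda^{d^{n-1}}\qquad\text{for every } n\ge1.$$
In particular, if $\Gamma$ is perfect, e.g.\ $\Gamma=A_d$, then for almost all $a$ the group $\Image\rho^{(n)}_{f,a}$ is the full iterated wreath product $[\Gamma]^n=\Gamma\wr\cdots\wr\Gamma$ for every $n$.
\end{theorem}

For indecomposable $f$ one has $\Lambda=\soc(\Gamma)$, so the theorem settles the question of \cite{KNR}. It does so with all $n$ in place of infinitely many $n$, and almost all $a$ in place of infinitely many $a$. The closest earlier results require $f$ to be postcritically finite (PCF). For such $f$, \cite[Proposition 6.1]{KNR} gives infinitely many $a$ under assumptions on the inertia groups, and \cite{BGJT} treats the case of $p$-groups.

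As a consequence, the bound $\varepsilon$ in \cite[Corollary 1.3]{KNR} can be replaced by $0$. Following that paper, say that $f$ mod $\fp$ is {\it $C$-stable} over $a$ if $f^{\circ n}(x)-a$ has at most $C$ irreducible factors mod $\fp$ for every $n$.

\begin{cor}\label{cor:density}
Let $f$ be as in Theorem \ref{thm:large}. Then for almost all $a\in K$:\\
(1) for every $a_0\in K$, the primes $\fp$ such that $f^{\circ n}(a_0)\equiv a$ mod $\fp$ for some $n\ge1$ have density $0$;\\
(2) for every $C\in\mathbb N$, the primes $\fp$ such that $f$ mod $\fp$ is $C$-stable over $a$ have density~$0$.
\end{cor}

The geometric counterpart of (1), in which $a$ is transcendental, was recently determined for all polynomials by Fari\~na-Asategui and Radi \cite{FR}. Our main theorem, Theorem \ref{thm:main}, also allows $f$ to vary in a family. For the family of all monic polynomials it yields:

\begin{theorem}\label{thm:odoni}
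Let $d\ge2$ and $A>0$. Among the monic $f\in\Z[x]$ of degree $d$ with coefficients in $[-B,B]$, all but $O_{d,A}(B^d/(\log B)^A)$ have the following properties:\\
(1) every iterate of $f$ is irreducible over $\Q$;\\
(2) if $d\ge3$, the kernel of $\Gal(f^{\circ n},\Q)\to\Gal(f^{\circ(n-1)},\Q)$ contains $A_d^{d^{n-1}}$ for every $n\ge1$;\\
(3) if $d\ge3$, then for every $a_0\in\Z$, the primes dividing some $f^{\circ n}(a_0)$, $n\ge1$, have density~$0$.
\end{theorem}

Odoni \cite{Odoni} obtained (3) for a density one set of polynomials with $\varepsilon$ in place of $0$. Property (1) was known for a density one set of quadratic polynomials \cite{ALOS}, and in higher degree for the positive proportion given by Eisenstein polynomials.

\subsubsection*{Base points that are periodic modulo a prime}
The proof builds on the proofs of HIT by congruences \cite{Fried,Ekedahl}. The new point is that one congruence can serve infinitely many levels.

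For example, let $f=x^3+x+1$ and let $a\equiv10$ mod $22$ be an integer. Then $f(x)-a$ is irreducible mod $2$. Modulo $11$, the point $a\equiv-1$ is fixed by $f$, the point $5$ maps to it, and neither is critical. By Hensel's lemma, $f^{\circ n}(x)-a$ therefore has a root $\beta\equiv5$ in $\Z_{11}$ for {\it every} $n\ge1$. As $f(x)-5$ is irreducible mod $11$, the polynomial $f(x)-\beta$ is irreducible over $\Q(\beta)$. By induction, all $f^{\circ n}(x)-a$ are irreducible.

In general, a cycle of length $m$ serves one residue class of levels mod $m$. To cover all levels and almost all $a$, we need such configurations with the same $m$ at many primes. We obtain them by reducing configurations in characteristic $0$, whose existence is an irreducibility theorem in its own right:

\begin{theorem}\label{thm:preper}
Let $f$ and $h$ be as in Theorem \ref{thm:hit}, with $\deg h\ge2$. Then $f$ has infinitely many preperiodic points $y\in\overline K$ such that $h^{-1}(y)$ contains no $K(y)$-rational point.
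\end{theorem}

Related irreducibility theorems for torsion points of algebraic groups are due to Dvornicich and Zannier \cite{DZ,Zannier}, and the transfer from torsion points to other points through congruences appears in \cite{Zannier}. A general $f$ has no underlying group. In \S\ref{sec:preper} we instead start from a suitable point over a finite field, and lift it to preperiodic points without enlarging its residue field.

\subsubsection*{What remains open}
We do not prove eventual stability at every nonperiodic point, and we do not claim that the exceptional sets are thin. In Theorem \ref{thm:odoni}(2) the signs are not controlled, so the finiteness of the index in the full automorphism group of the tree remains open. Our deduction of (3) requires $d\ge3$.

\section{Preliminaries}\label{sec:prelim}
Throughout, $K$ is a number field. For a prime $\fp$ of $K$, let $K_\fp$ be the completion, $O_\fp$ its ring of integers, and $k_\fp$ the residue field, of cardinality $\Np$. Connectedness and irreducibility refer to the given base field, not to its algebraic closure. The {\it orbit} of a point is its forward orbit, including the point itself.

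\subsection{Covers and specialization}\label{sec:covers}
A {\it $\Gamma$-cover} $Y\to U$ is a torsor under a finite group $\Gamma$; in particular it is finite \'etale. For connected $U$, its {\it monodromy group} is the image of $\pi_1(U)$ in $\Gamma$. If $U$ is normal, this group does not change when $U$ is replaced by a dense open subset.

If $U$ is a variety over $K$ and $w\in U(\overline K)$, we denote by $\Gamma_w\le\Gamma$ the image of the absolute Galois group of $K(w)$. It is defined up to conjugacy, and equals $\Gamma$ if and only if the fiber over $w$ is irreducible over $K(w)$. Similarly, a point $w$ with values in a finite field has a Frobenius element $\Frob_w\in\Gamma$, defined up to conjugacy. We write $\sim$ for conjugacy in $\Gamma$.

\begin{lemma}\label{lem:frob}
Let $\cY\to\cU$ be a $\Gamma$-cover over $O_\fp$ which is a model of $Y\to U$, and let $L/K_\fp$ be a finite extension with residue field $k_L$. If $w\in\cU(O_L)$ is algebraic over $K$ and has reduction $\bar w\in\cU(k_L)$, then $\Gamma_w$ contains a conjugate of $\Frob_{\bar w}$.
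\end{lemma}
\begin{proof}
The fiber over $w$ is finite \'etale over $O_L$, so the image in $\Gamma$ of the absolute Galois group of $L$ is generated by $\Frob_{\bar w}$. Since $K(w)\subseteq L$, this image lies in $\Gamma_w$.
\end{proof}

Recall Jordan's lemma: a subgroup of a finite group which meets every conjugacy class is the whole group. We use HIT in the following form \cite[\S\S3.3--3.4]{SerreTopics}. If $Y$ is an integral variety and $Y\to\A^N_K$ is dominant and generically finite of degree $D$, then the fiber over every $z\in K^N$ outside a thin set is the spectrum of a field of degree $D$ over $K$. We also need two forms of Chebotarev's theorem.

\begin{theorem}\label{thm:cheb}
(1) Let $Y\to U$ be a connected $\Gamma$-cover of a dense open $U\subseteq\mP^1_{\F_q}$, and let $\sigma\in\Gamma$ act on the constant field of $Y$ as the $q$-th power map. Then for all sufficiently large $r\equiv1$ mod $\#\Gamma$, there is $w\in U(\F_{q^r})$ with $\F_q(w)=\F_{q^r}$ and $\Frob_w\sim\sigma$.

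(2) Let $\cW$ be an integral scheme, smooth of finite type and relative dimension $s$ over a ring of $S$-integers of $K$. Let $\sigma$ lie in the monodromy group of a $\Gamma$-cover of $\cW$. Then, as $X\to\infty$,
$$\sum_{\fp\notin S,\ \Np\le X}\frac{\#\{w\in\cW(k_\fp):\Frob_w\sim\sigma\}}{\Np^{s+1}}\ \ge\ \Big(\frac1{\#\Gamma}-o(1)\Big)\log\log X.$$
\end{theorem}
\begin{proof}
Part (1) follows from \cite[Proposition 6.4.8]{FJ}. In (2), by \cite[\S9.3]{SerreNX} the number of closed points of $\cW$ with Frobenius conjugate to $\sigma$ and residue field of size at most $X$ is asymptotic to $\delta X^{s+1}/((s+1)\log X)$, where $\delta\ge1/\#\Gamma$. Only $O(X^{s+1/2})$ of them have a nonprime residue field, and each of the others lies in some $\cW(k_\fp)$. Partial summation gives the assertion.
\end{proof}

\subsection{Sparse sets}\label{sec:sparse}
\begin{defn}
Let $N\ge1$ and $\kappa>0$. A set $E\subseteq K^N$ is {\it $\kappa$-sifted} if there are subsets $\Omega_\fp\subseteq k_\fp^N$, one for each prime $\fp$, such that no $\fp$-integral point of $E$ reduces into $\Omega_\fp$, and such that the proportions $\omega_\fp:=\#\Omega_\fp/\Np^N$ satisfy
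$$\omega_\fp=O(1/\Np),\qquad \sum_{\Np\le X}\omega_\fp\ge\kappa\log\log X\quad\text{for all large }X.$$
We call $E$ {\it sparse} if, for every $\kappa>0$, it is a finite union of $\kappa$-sifted sets.
\end{defn}

Subsets and finite unions of sparse sets are sparse. So are their images under automorphisms of $\A^N_K$, since these reduce to bijections modulo all but finitely many primes.

\begin{lemma}\label{lem:sparse}
(1) Thin sets are sparse.

(2) Let $E\subseteq K^N$ be sparse, $e:=[K:\Q]$ and $A>0$. Then $E$ contains $O(B^{eN}/(\log B)^A)$ points of $O_K^N$ whose coordinates have all conjugates bounded by $B$. It contains $O(B^{e(N+1)}/(\log B)^A)$ points $z$ for which $(1:z)$ has absolute multiplicative height at most $B$.
\end{lemma}
\begin{proof}
(1) By \cite[Theorem 3.6.2]{SerreTopics}, a thin set misses a fixed positive proportion of $k_\fp^N$ for all $\fp$ in a set of primes of positive density. For large such $\fp$, let $\Omega_\fp$ consist of $C\cdot\Np^{N-1}$ of the missed points, where the integer $C$ is large in terms of $\kappa$.

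(2) We may assume that $E$ is $A$-sifted and, after discarding finitely many $\Omega_\fp$ at the cost of a bounded change in $\sum\omega_\fp$, that all $\omega_\fp<1$. The large sieve \cite[\S12.1]{SerreMW} bounds the first count by $O(B^{eN}/L)$, where
$$L=\sum_{\mathfrak a}\ \prod_{\fp\mid\mathfrak a}\frac{\omega_\fp}{1-\omega_\fp}$$
and $\mathfrak a$ runs over the squarefree ideals of norm at most $B^{1/2}$. Form a random ideal by including each $\fp$ with $\Np\le B^\eta$ independently with probability $\omega_\fp$. The expected logarithm of its norm is $O(\eta\log B)$. So for a small fixed $\eta>0$, its norm is at most $B^{1/2}$ with probability at least $1/2$. Hence
$$L\ge\tfrac12\prod_{\Np\le B^\eta}(1-\omega_\fp)^{-1}\gg(\log B)^A.$$
For the second count, represent $(1:z)$ by a vector in $O_K^{N+1}$ of size $O(B)$. Modulo $\fp$, this vector avoids $\{(\lambda,\lambda w):\lambda\in k_\fp^\times,\ w\in\Omega_\fp\}$, a set of proportion $(1-1/\Np)\omega_\fp$. The same argument then applies.
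\end{proof}

\section{Specialization at preperiodic points}\label{sec:preper}
The following proposition shows that every conjugacy class occurs over preperiodic points.

\begin{prop}\label{prop:preper}
Let $f\in K(x)$ have degree $d\ge2$, let $U\subseteq\A^1_K$ be a dense open set containing no critical point of $f$, and let $Y\to U$ be a connected $\Gamma$-cover. For every $\sigma\in\Gamma$ there are an integer $\tau\ge1$ and infinitely many $y\in\overline K$ such that $f^{\circ\tau}(y)$ is periodic, the orbit of $y$ lies in $U$, and $\Gamma_y$ contains a conjugate of $\sigma$.
\end{prop}

Over a finite field all points are preperiodic, so the difficulty lies in lifting. Hensel's lemma does not lift a cycle whose multiplier is $1$. We get around this by allowing the period to grow. The quotients $E_j$ below are those used by Lubin in his proof of Sen's theorem \cite{Lubin}.

\begin{lemma}\label{lem:lift}
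Let $L$ be a finite unramified extension of $\Q_p$, and let $f\in L(x)$ have degree $d\ge2$ and good reduction $\bar f$. Let $\bar x\in k_L$ be a periodic point of $\bar f$ whose orbit contains no critical point. Then $f$ has infinitely many periodic points which reduce to $\bar x$ and generate totally ramified (possibly trivial) extensions of $L$.
\end{lemma}
\begin{proof}
Let $O:=O_L$, let $x_0\in O$ lift $\bar x$, and let $m$ be a period of $\bar x$. Expand
$$g(z):=f^{\circ m}(x_0+z)-x_0\in O[[z]].$$
Then $g(0)\in pO$ and $g'(0)\in O^\times$. Hence $(z,c)\mapsto(g(z),g'(z)c)$ is a permutation of the finite set $(pO/p^2O)\times(O/p^2O)^\times$, and some power of it fixes $(0,1)$. Replacing $m$ by a multiple, we may thus assume that
\begin{equation}\label{eq:normal}
g(0)\equiv0,\qquad g'(0)\equiv1\pmod{p^2}.
\end{equation}
All iterates of $g$ then satisfy \eqref{eq:normal} as well.

For $j\ge0$ put $g_j:=g^{\circ p^j}$, and define $D_{i,j}\in O[[z_1,z_2]]$ by
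$$g_j^{\circ i}(z_1)-g_j^{\circ i}(z_2)=(z_1-z_2)D_{i,j}(z_1,z_2).$$
Substituting $(z_1,z_2)=(g_j(z),z)$ and summing over $0\le i<p$ gives
$$g_{j+1}(z)-z=(g_j(z)-z)E_j(z),\qquad E_j(z):=\sum_{i=0}^{p-1}D_{i,j}(g_j(z),z)\in O[[z]].$$
By \eqref{eq:normal}, we have $D_{i,j}(g_j(0),0)\equiv(g_j^{\circ i})'(0)\equiv1$ mod $p^2$, so that $E_j(0)\equiv p$ mod $p^2$. Moreover $E_j\not\equiv0$ mod $p$, since no iterate of $\bar f$ is the identity. By Weierstrass preparation, $E_j$ is a unit times an Eisenstein polynomial of positive degree. Let $\xi_j$ be a root of this polynomial. Then $L(\xi_j)/L$ is totally ramified, and $x_0+\xi_j$ is a periodic point of $f$ reducing to $\bar x$.

It remains to see that infinitely many of the $\xi_j$ are distinct. For $k>j$ the point $\xi_j$ is fixed by $g_k$, and
$$E_k(\xi_j)=1+\lambda_k+\dots+\lambda_k^{p-1},\qquad\lambda_k:=g_k'(\xi_j).$$
This vanishes only if $\lambda_k$ is a primitive $p$-th root of unity. As $\lambda_{k+1}=\lambda_k^p$, this happens for at most one $k>j$.
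\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:preper}]
Let $K'$ be the algebraic closure of $K$ in the function field of $Y$. Spread the cover out to a $\Gamma$-cover $\cY\to\cU$ over a ring of $S$-integers, with $\cU$ open in $\A^1$. Enlarge $S$ so that the following hold for all $\fp\notin S$: the prime $\fp$ is unramified over $\Q$ and in $K'$; the map $f$ has good reduction and is \'etale on $\cU$; and the fibers of $\cY$ over the primes of $K'$ above $\fp$ are nonempty and geometrically connected.

Choose $\fp\notin S$ and a prime $\fp'$ of $K'$ above it with Frobenius element $\sigma|_{K'}$, and put $q:=\Np$. The fiber of $\cY$ over $\fp'$ is a connected Galois cover of $\cU_{\F_q}$. Its group is the stabilizer of $\fp'$ in $\Gamma$. This group contains $\sigma$, which acts on the constant field as the $q$-th power map. By Theorem \ref{thm:cheb}(1), for every large $r\equiv1$ mod $(d!\cdot\#\Gamma)$ there is a point $\bar y\in\cU(\F_{q^r})$ of degree $r$ over $\F_q$ with $\Frob_{\bar y}\sim\sigma$. Fix such an $r$ which exceeds the degrees of the finitely many points of $\mP^1_{\F_q}\setminus\cU_{\F_q}$.

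We claim that the orbit of $\bar y$ lies in $\cU$. If $w$ has degree $r$, then $[\F_q(w):\F_q(\bar f(w))]$ divides $r$ and is at most $d$. Since $r$ is prime to $d!$, this index is $1$. So all points in the orbit of $\bar y$ have degree $r$, and the claim follows from the choice of $r$. In particular, the orbit contains no critical point.

Choose $\tau\ge1$ such that $\bar x:=\bar f^{\circ\tau}(\bar y)$ is periodic, and let $L/K_\fp$ be unramified of degree $r$. Let $x$ be any of the infinitely many periodic lifts of $\bar x$ given by Lemma \ref{lem:lift}. Since $\bar f^{\circ\tau}$ is \'etale at $\bar y$, Hensel's lemma gives a lift $y\in O_{L(x)}$ of $\bar y$ with $f^{\circ\tau}(y)=x$. The point $y$ is preperiodic, hence algebraic over $K$. Its orbit lies in $U$ because its reduction lies in $\cU$. Finally, the residue field of $L(x)$ is still $\F_{q^r}$, so $\Gamma_y$ contains a conjugate of $\sigma$ by Lemma \ref{lem:frob}.
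\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:preper}]
Let $U\subseteq\A^1_K$ be the complement of the branch points of $h$ and the critical points of $f$. Apply Proposition \ref{prop:preper} to the Galois closure of $h$ over $U$, with $\sigma$ acting on a fiber of $h$ without fixed points. Such a $\sigma$ exists by Jordan's lemma.
\end{proof}

\section{The main theorem}\label{sec:main}
Let $u=(u_1,\dots,u_s)$, $s\ge0$, be parameters, and let $f\in K(u)(x)$ have degree $d\ge2$. Choose a dense open $V\subseteq\A^s_K$ over which $f$ defines a finite flat morphism of degree $d$,
$$F:V\times\mP^1\to V\times\mP^1,\qquad(b,x)\mapsto(b,f_b(x)).$$
The case $s=0$ is that of a single rational function, and suffices for everything except Theorem \ref{thm:odoni}.

\begin{theorem}\label{thm:main}
Let $\pi:Y\to U$ be a connected $\Gamma$-cover of a dense open $U\subseteq V\times\A^1$. Then every $z=(b,a)\in K^{s+1}$ outside a sparse set has the following property for all $n\ge0$:
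\begin{enumerate}
\item[$(P_n)$] the fiber $(F^{\circ n})^{-1}(z)$ is a single reduced closed point $\beta_n$, this point lies in $U$, and $\Gamma_{\beta_n}=\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
The assertion only becomes stronger if we shrink $U$ or replace $Y$ by a larger connected Galois cover. We may therefore assume that $F$ is \'etale on $U$ and on $F^{-1}(U)$, and that $\pi$ factors through $F:F^{-1}(U)\to U$. Then $\Gamma$ acts transitively on the geometric fibers of $F$ over $U$. Thus
\begin{equation}\label{eq:step}
(P_{n-1})\ \text{ implies that }(F^{\circ n})^{-1}(z)\text{ is a single reduced closed point}.
\end{equation}
Fix $\kappa>0$. We shall cover the set of exceptional $z$ by finitely many $\kappa$-sifted sets.

\smallskip
\noindent{\it Step 1: Preperiodic hypersurfaces.} By HIT there is $(b_0,x_0)\in U(K)$ with irreducible fiber in $Y$. The cover $Y_{b_0}\to U_{b_0}$ is then connected. Apply Proposition \ref{prop:preper} to this cover, to $f_{b_0}$, and to each $\sigma\in\Gamma$. Since $\tau$ may be increased, we can use the same $\tau$ for all $\sigma$.

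Fix $\sigma$ and one of the resulting points $y$. Let $m$ be the exact period of $f_{b_0}^{\circ\tau}(y)$, and $\lambda$ the multiplier of its cycle. By Fatou's theorem \cite[\S13]{Milnor}, only finitely many cycles of $f_{b_0}$ have multiplier $1$. After discarding finitely many $y$, we may assume $\lambda\ne1$. On the open set $\bigcap_{i=0}^{\tau+m}(F^{\circ i})^{-1}(U)$ consider the regular function
$$\phi(b,x):=f_b^{\circ(\tau+m)}(x)-f_b^{\circ\tau}(x).$$
It vanishes at $(b_0,y)$, where $\partial\phi/\partial x=(\lambda-1)(f_{b_0}^{\circ\tau})'(y)\ne0$. Let $W_y$ be the connected component of the $K$-variety $\{\phi=0,\ \partial\phi/\partial x\ne0\}$ containing $(b_0,y)$. It is smooth and irreducible of dimension $s$, and the orbits of its points lie in $U$. Since it contains $(b_0,y)$, the monodromy group of $Y$ over $W_y$ contains a conjugate of $\sigma$.

The closure of $W_y$ in $V\times\mP^1$ lies in $\{F^{\circ(\tau+m)}=F^{\circ\tau}\}$, and so has finitely many points over $b_0$. Hence infinitely many distinct closures occur as $y$ varies. Fix an integer $\ell>\kappa d^\tau\#\Gamma$. For each $\sigma$, choose $\ell$ varieties $W_{\sigma,1},\dots,W_{\sigma,\ell}$ of this kind with distinct closures. By shrinking them, which does not change their monodromy groups, we make them pairwise disjoint. Let $M$ be a common multiple of all periods involved, so that $F^{\circ(\tau+M)}=F^{\circ\tau}$ on every $W_{\sigma,i}$.

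Now spread everything out over a ring of $S$-integers. For large enough $S$, we obtain a $\Gamma$-cover $\cY\to\cU$, with $\cU$ open in $\A^{s+1}$, and a model of $F$ which is finite flat of degree $d$ and \'etale on $\cU$. For each $\sigma$ we also obtain smooth, pairwise disjoint models $\cW_{\sigma,1},\dots,\cW_{\sigma,\ell}\subseteq\cU$. Their points have orbits in $\cU$ and satisfy $F^{\circ(\tau+M)}=F^{\circ\tau}$.

\smallskip
\noindent{\it Step 2: The congruence conditions.} For $\fp\notin S$, let $\Sigma_{\sigma,\fp}$ be the set of $w\in\cU(k_\fp)$ whose orbit lies in $\cU$ and for which
$$F^{\circ(\tau+M)}(w)=F^{\circ\tau}(w),\qquad\Frob_w\sim\sigma.$$
For each value of the parameter, the first equation has at most $d^{\tau+M}+d^\tau$ solutions. Thus $\#\Sigma_{\sigma,\fp}=O(\Np^s)$. On the other hand, Theorem \ref{thm:cheb}(2) applied to the $\cW_{\sigma,i}$ gives
$$\sum_{\fp\notin S,\ \Np\le X}\frac{\#\Sigma_{\sigma,\fp}}{\Np^{s+1}}\ge\Big(\frac{\ell}{\#\Gamma}-o(1)\Big)\log\log X.$$
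For $0\le j<M$ put
$$\Omega_{\sigma,j,\fp}:=F^{\circ(\tau+j)}(\Sigma_{\sigma,\fp})\subseteq\cU(k_\fp),$$
and let $\Omega_{\sigma,j,\fp}$ be empty for $\fp\in S$. The map $F^{\circ\tau}$ is at most $d^\tau$-to-one, and sends $\Sigma_{\sigma,\fp}$ into the set of periodic points, on which $F$ is injective. Hence
$$d^{-\tau}\#\Sigma_{\sigma,\fp}\le\#\Omega_{\sigma,j,\fp}\le\#\Sigma_{\sigma,\fp}.$$
Let $E_{\sigma,j}$ be the set of $z\in K^{s+1}$ for which there is no prime $\fp$ such that $z$ is $\fp$-integral and reduces into $\Omega_{\sigma,j,\fp}$. By the choice of $\ell$, each $E_{\sigma,j}$ is $\kappa$-sifted.

Property $(P_n)$ says that the fiber of $F^{\circ n}\circ\pi$ over $z$ is the spectrum of a field of degree $d^n\#\Gamma$. So by HIT, the set $E_0$ of those $z$ which violate $(P_n)$ for some $n<\tau$ is thin. It is sparse by Lemma \ref{lem:sparse}.

\smallskip
\noindent{\it Step 3: Induction on the level.} Suppose that $z$ lies neither in $E_0$ nor in any of the finitely many sets $E_{\sigma,j}$. We show that $(P_n)$ holds for all $n$, which completes the proof. Let $n\ge\tau$ and assume $(P_{n-1})$. By \eqref{eq:step}, the fiber $(F^{\circ n})^{-1}(z)$ is a single reduced closed point $\beta_n$.

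Let $\sigma\in\Gamma$, and let $j\equiv n-\tau$ mod $M$ with $0\le j<M$. Since $z\notin E_{\sigma,j}$, there are $\fp\notin S$ and $w\in\Sigma_{\sigma,\fp}$ such that $z$ reduces to $F^{\circ(\tau+j)}(w)=F^{\circ n}(w)$. The orbit of $w$ lies in $\cU$, so $F^{\circ n}$ is \'etale at $w$. By Hensel's lemma, $w$ lifts to a point $\beta\in\cU(O_\fp)$ with $F^{\circ n}(\beta)=z$. This is a $K_\fp$-point of the fiber, and therefore lies on $\beta_n$. Thus $\beta_n\in U$, and $\Gamma_{\beta_n}$ contains a conjugate of $\sigma$ by Lemma \ref{lem:frob}. As $\sigma$ was arbitrary, Jordan's lemma gives $\Gamma_{\beta_n}=\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hit}]
Take $s=0$, let $U\subseteq\A^1_K$ be the complement of the branch locus of $h$, and let $Y\to U$ be the Galois closure of $h$. Under $(P_n)$, the fiber of $f^{\circ n}\circ h$ over $a$ is $h^{-1}(\beta_n)$. It is reduced since $\beta_n\in U$, and irreducible since $\Gamma_{\beta_n}=\Gamma$.
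\end{proof}

\section{Large kernels at all levels}\label{sec:large}
Theorem \ref{thm:main} determines the Galois action on a bounded number of levels above each vertex of the tree of preimages. To obtain large kernels, we must also show that distant parts of the tree behave independently. It turns out that two levels suffice for this.

Let $T$ be the $d$-ary rooted tree, $T_n$ its $n$-th level, and $H\le\Aut(T)$ a closed subgroup. For a vertex $v$, let $\Gamma_v$ be the group induced by the stabilizer $H_v$ on the children of $v$. Let
$$N_n\le\prod_{v\in T_n}\Gamma_v$$
be the group induced on $T_{n+1}$ by the elements of $H$ which fix $T_n$ pointwise. Suppose we are given normal subgroups $\Lambda_v\trianglelefteq\Gamma_v$ such that each $h\in H$ conjugates $\Lambda_v$ to $\Lambda_{h(v)}$. Let $\Delta_v$ be the last term of the lower central series of $\Lambda_v$.

\begin{prop}\label{prop:tree}
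Assume that for every vertex $w$:
\begin{itemize}
\item[i)] $\Delta_w$ is transitive on the children of $w$;
\item[ii)] the group induced by $H_w$ on the two levels above $w$ contains $\prod_v\Lambda_v$, where $v$ runs over the children of $w$.
\end{itemize}
Then for every $n\ge0$:\\
(1) for distinct $v,v'\in T_n$, the projection of $N_n$ to $\Gamma_v\times\Gamma_{v'}$ contains $\Lambda_v\times\Lambda_{v'}$;\\
(2) $N_n$ contains $\prod_{v\in T_n}\Delta_v$.
\end{prop}

\begin{proof}
Note that i) forces $d\ge3$. The case $n=0$ is trivial, so let $n\ge1$ and assume (2) for $n-1$. For $v'\in T_n$, let $N(v')\trianglelefteq N_n$ be the kernel of the projection to $\Gamma_{v'}$. For (1) it suffices to prove that
\begin{equation}\label{eq:separate}
\text{the projection of $N(v')$ to $\Gamma_v$ contains $\Lambda_v$ whenever $v\ne v'$.}
\end{equation}

Fix $w\in T_{n-1}$, with children $v_1,\dots,v_d$. Let $R$ consist of the elements of $H_w$ which act on $\{v_1,\dots,v_d\}$ through $\Delta_w$ and fix all other vertices of $T_n$. Then $R\trianglelefteq H_w$, and $R$ is transitive on the $v_i$ by the induction hypothesis.

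Let $i\ne j$ and $\lambda\in\Lambda_{v_i}$. Choose $r\in R$ with $r(v_i)=v_j$. By ii), some $h\in H_w$ acts on the two levels above $w$ as $\lambda$ at $v_i$ and trivially elsewhere. The commutator $hrh^{-1}r^{-1}$ lies in $R$ and fixes $v_1,\dots,v_d$, so it fixes all of $T_n$. It thus defines an element
\begin{equation}\label{eq:comm}
y\in N_n\quad\text{with}\quad y_{v_i}=\lambda,\quad y_{v_j}\in\Lambda_{v_j},\quad y_{v_k}=1\ \text{ for }k\ne i,j.
\end{equation}
Since $d\ge3$, this proves \eqref{eq:separate} when $v$ and $v'$ are both children of $w$.

Suppose next that $v'\in T_n$ is not a child of $w$. Let $P_i$ and $P_i'\trianglelefteq P_i$ be the projections of $N_n$ and $N(v')$ to $\Gamma_{v_i}$. By \eqref{eq:comm} we have $\Lambda_{v_i}\le P_i$, and we must show that the groups
$$Q_i:=\Lambda_{v_i}P_i'/P_i'$$
are trivial. Since $R$ fixes $v'$, it normalizes $N(v')$, so the $Q_i$ are isomorphic to each other. The homomorphism $N_n\to\prod_{i<d}P_i/P_i'$ factors through $N_n/N(v')$, which embeds in $S_d$. By \eqref{eq:comm} with $j=d$, its image contains $Q_1\times\dots\times Q_{d-1}$.

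If a prime $p$ divided $\#Q_i$, then $(\Z/p\Z)^{d-1}$ would thus be a quotient of a subgroup of $S_d$. The exponent of $p$ in $d!$ is at most $(d-1)/(p-1)$. So $p=2$, and a Sylow $2$-subgroup of $S_d$ would be elementary abelian of order $2^{d-1}$. But this subgroup has order $2$ for $d=3$, and contains a $4$-cycle for $d\ge4$. Hence $Q_i=1$. This proves \eqref{eq:separate} and (1).

For (2), fix $v\in T_n$ and let $v_1',\dots,v_k'$ be the other vertices of $T_n$. The iterated commutator $[\dots[N(v_1'),N(v_2')],\dots,N(v_k')]$ lies in every $N(v_i')$, so it is supported at $v$. By \eqref{eq:separate}, its projection to $\Gamma_v$ contains the $k$-th term of the lower central series of $\Lambda_v$, and hence $\Delta_v$.
\end{proof}

We return to a family $f\in K(u)(x)$ as in \S\ref{sec:main}, and form the groups $\Mon(f^{\circ n})$ over $K(u,t)$.

\begin{theorem}\label{thm:kernels}
Let $\Lambda$ be a normal subgroup of $\Mon(f)$ such that the kernel of $\Mon(f^{\circ2})\to\Mon(f)$ contains $\Lambda^d$. Assume that the last term $\Delta$ of the lower central series of $\Lambda$ is transitive. Then for almost all $(b,a)\in K^{s+1}$, the map $f_b$ is stable over $a$, and the Galois group of its tree of preimages of $a$ satisfies the assumptions of Proposition \ref{prop:tree}, with $(\Gamma_v,\Lambda_v)\cong(\Mon(f),\Lambda)$ for all $v$. In particular,
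$$\ker\big(\Image\rho^{(n)}_{f_b,a}\to\Image\rho^{(n-1)}_{f_b,a}\big)\supseteq\Delta^{d^{n-1}}\qquad\text{for every }n\ge1.$$
\end{theorem}
\begin{proof}
Let $G:=\varprojlim\Mon(f^{\circ n})$ act on the tree $T$ of preimages of $t$. Each vertex $v$ is transcendental over $K(u)$. The substitution $t\mapsto v$ therefore identifies $\Mon(f^{\circ k})$ with the group induced by $G_v$ on the $k$ levels above $v$, uniquely up to inner automorphisms. In particular, $\Lambda$ determines groups $\Lambda_v$, and these are permuted by $G$. By assumption, $G$ satisfies i) and ii).

Apply Theorem \ref{thm:main} to the Galois closure of $F^{\circ2}$, over an open set $U$ above which $F^{\circ2}$ is \'etale. For almost all $(b,a)$, the map $f_b$ is stable over $a$, and
\begin{equation}\label{eq:two}
\Gal(f_b^{\circ2}(x)-\beta,K(\beta))\cong\Mon(f^{\circ2})
\end{equation}
for every vertex $\beta$ of the tree of preimages of $a$. All $F^{\circ n}$ are then \'etale over $(b,a)$. So specialization identifies this tree with $T$, and its Galois group with a decomposition group $H\le G$. By \eqref{eq:two}, the groups $H_v\le G_v$ induce groups of the same order on the two levels above $v$, and hence the same group. Thus $H$ satisfies i) and ii) as well.
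\end{proof}

\begin{remark}\label{rem:generic}
If $d\ge3$ and $\Mon(f^{\circ2})=S_d\wr S_d$, the theorem applies with $\Lambda=S_d$ and $\Delta=A_d$. This includes the solvable cases $d=3,4$, and $f$ need not be a polynomial.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:large}]
The group $\Lambda$ is perfect, so $\Delta=\Lambda$. By Theorem \ref{thm:kernels}, it suffices to show that $\Lambda$ is transitive and that $N:=\ker(\Mon(f^{\circ2})\to\Gamma)$ contains $\Lambda^d$.

We use the following results of \cite[\S3.1 and Corollaries 4.4, 4.5]{KNR}. Let $g_1,\dots,g_k$ be polynomials satisfying the assumptions made on the $f_i$. Then each $\Mon(g_i)$ is a primitive almost simple group, and
\begin{equation}\label{eq:knr}
\ker\big(\Mon(g_1\circ\dots\circ g_k)\to\Mon(g_1\circ\dots\circ g_{k-1})\big)\supseteq\soc(\Mon(g_k))^{\deg g_1\cdots\deg g_{k-1}}.
\end{equation}
For $r=1$ this is already what we need, since $\Gamma/\soc(\Gamma)$ is solvable by Schreier's conjecture.

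In general, $\Lambda$ maps onto the last term of the derived series of $\Mon(f_1\circ\dots\circ f_i)$. That term contains the perfect group $\soc(\Mon(f_i))^{d_1\cdots d_{i-1}}$, whose factors are transitive. By induction on $i$, the group $\Lambda$ is transitive.

Let $\nu(\cdot)$ denote the number of nonabelian composition factors. By \eqref{eq:knr}, we have $\nu(\Gamma)=\sum_{i=1}^rd_1\cdots d_{i-1}$ and $\nu(N)=d\,\nu(\Gamma)$. Let $\Gamma'\trianglelefteq\Gamma$ be the intersection of $N\le\Gamma^d$ with one coordinate. The group $N/\Gamma'$ embeds in the other $d-1$ coordinates. Filtering by these coordinates gives a normal series with $d-1$ factors, each isomorphic to a subnormal subgroup of $\Gamma$. Hence $\nu(N/\Gamma')\le(d-1)\nu(\Gamma)$, and so $\nu(\Gamma')=\nu(\Gamma)$. Thus $\Gamma/\Gamma'$ is solvable and $\Gamma'\supseteq\Lambda$, as required.

The last assertion follows by comparing orders, since $\Image\rho^{(n)}_{f,a}$ embeds in $[\Gamma]^n$.
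\end{proof}

\section{Prime divisors of orbits and stable primes}\label{sec:primes}
It remains to prove Corollary \ref{cor:density} and Theorem \ref{thm:odoni}. We treat fixed points by the martingale method of Jones \cite{Jones}, and cycles as in \cite[Proposition 5.1]{KNR}.

\begin{lemma}\label{lem:proportion}
Let $H$ satisfy the assumptions of Proposition \ref{prop:tree}. For $g\in H$ chosen according to Haar measure, let $X_n$ and $Z_n$ be the numbers of fixed points and of cycles of $g$ on $T_n$.\\
(1) If for all $v$, every coset of $\Lambda_v$ in $\Gamma_v$ contains a fixed point free element, then $\Pr(X_n>0)\to0$ as $n\to\infty$.\\
(2) For every $C$, we have $\Pr(Z_n\le C)\to0$ as $n\to\infty$.
\end{lemma}
\begin{proof}
Condition on the action of $g$ on $T_n$. Its action on $T_{n+1}$ is then uniformly distributed on a coset of $N_n$.

(1) We have $X_{n+1}=\sum_v\xi_v$, where $v$ runs over the $X_n$ fixed vertices in $T_n$, and $\xi_v$ is the number of fixed children of $v$. On any coset of a transitive group, the average number of fixed points is $1$. So by Proposition \ref{prop:tree}, each $\xi_v$ has mean $1$, and so does $\xi_v\xi_{v'}$ for $v\ne v'$. The $\xi_v$ are thus uncorrelated. By assumption each vanishes with probability at least $1/d!$, and hence has variance at least $1/d!$.

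It follows that $(X_n)$ is a martingale, and that $X_{n+1}$ has conditional variance at least $X_n/d!$. Since $|X_{n+1}-X_n|\le dX_n$, the conditional probability that $X_{n+1}\ne X_n$ is at least $1/(d!\,d^2X_n)$ whenever $X_n>0$. So for each $m>0$, the probability that $X_n=m$ for all large $n$ is $0$. On the other hand, a nonnegative integer-valued martingale is almost surely eventually constant. Therefore $X_n=0$ for all large $n$, almost surely.

(2) Let $v\in T_n$ lie on a cycle of $g$ of length $m$. Multiplying the action of $g$ on $T_{n+1}$ by $\delta\in\Delta_v\le N_n$ multiplies the permutation induced by $g^m$ on the children of $v$ by $\delta$. As $\Delta_v$ is transitive, $g^m$ fixes a given child of $v$ with conditional probability $1/d$. In that event the cycle lifts to at least two cycles, so that $Z_{n+1}>Z_n$. Since $(Z_n)$ is nondecreasing, $Z_n\to\infty$ almost surely.
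\end{proof}

\begin{prop}\label{prop:density}
In the setting of Theorem \ref{thm:kernels}, assume that every coset of $\Lambda$ in $\Mon(f)$ contains a fixed point free element. Then for almost all $(b,a)\in K^{s+1}$, assertions (1) and (2) of Corollary \ref{cor:density} hold for $f_b$ and $a$.
\end{prop}
\begin{proof}
Let $(b,a)$ satisfy the conclusion of Theorem \ref{thm:kernels}, and fix $m\ge1$. For all but finitely many $\fp$, the map $f_b$ has good reduction, and the closed points of the fiber of $f_b^{\circ m}$ over $a$ mod $\fp$ correspond to the cycles of a Frobenius element at $\fp$ on $T_m$. By Chebotarev's theorem, the primes in (2) have upper density at most $\Pr(Z_m\le C)$.

For (1), stability gives $f_b^{\circ n}(a_0)\ne a$ for all $n\ge1$. So only finitely many $\fp$ satisfy $f_b^{\circ n}(a_0)\equiv a$ for some $1\le n<m$. If the congruence holds for some $n\ge m$, then the above fiber has a $k_\fp$-point. The primes in (1) thus have upper density at most $\Pr(X_m>0)$. By Lemma \ref{lem:proportion}, both bounds tend to $0$ as $m\to\infty$.
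\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:density}]
The assumptions of Theorem \ref{thm:kernels} were checked in the proof of Theorem \ref{thm:large}. The image in $\Mon(f_1)$ of a coset of $\Lambda$ is a coset of $\soc(\Mon(f_1))$. Every such coset contains a fixed point free element, as shown in the proof of \cite[Proposition 5.2]{KNR}. The preimages of this element in $\Gamma$ are fixed point free as well, so Proposition \ref{prop:density} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:odoni}]
Let $K=\Q$ and $s=d-1$, and consider the family
$$g(x)=x^d+u_1x^{d-2}+\dots+u_{d-1}.$$
For $(b,a)\in\Q^d$ put $f(x):=g_b(x+a)-a$, so that $f^{\circ n}(x)=g_b^{\circ n}(x+a)-a$. The coefficient of $x^{d-1}$ in $f$ is $da$. It follows that the map sending $(b,a)$ to the $d$ lower coefficients of $f$ is an automorphism of $\A^d_\Q$. It identifies the tree of preimages of $a$ under $g_b$ with that of $0$ under $f$, and it preserves sparse sets.

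By Theorem \ref{thm:main}, applied to the trivial cover, (1) holds outside a sparse set of $f$. By Odoni's theorem \cite{Odoni}, the $n$-th iterate of the generic monic polynomial of degree $d$ has Galois group $[S_d]^n$. Under the above automorphism this gives $\Mon(g^{\circ2})=S_d\wr S_d$. For $d\ge3$, Theorem \ref{thm:kernels} and Proposition \ref{prop:density} therefore apply with $\Lambda=S_d$ and $\Delta=A_d$. They give (2) and (3) outside a sparse set. Lemma \ref{lem:sparse}(2) now bounds the number of exceptions.
\end{proof}

\end{document}
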